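\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\hfk}{\mathit{HFK}}
\newcommand{\cfk}{\mathit{CFK}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
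\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sln}{\mathfrak{sl}_{n}}
\newcommand{\bgr}{\mathbf{gr}}
\newcommand{\writhe}{\mathrm{wr}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[From Khovanov--Rozansky Homology to Knot Floer Homology]{Spectral Sequences from Khovanov--Rozansky Homology to Knot Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Dowlin's conjecture that for every link $L$ in $S^3$ and every $n\ge 1$, the $\sln$ homology of $L$ is the $E_2$ page of a spectral sequence converging to $\hfk_n(L)$. The result holds in reduced, unreduced and equivariant forms, with absolute gradings. We deduce that HOMFLY-PT homology is the $E_2$ page of a spectral sequence converging to bigraded knot Floer homology, again for all links and in both reduced and unreduced forms.
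\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The link homologies of Khovanov and Rozansky \cite{KR,KR2} are defined by commutative algebra, and knot Floer homology by counting holomorphic discs. Two conjectures predict how they are related. Throughout the paper, links are oriented and lie in $S^3$, coefficients are rational, and reduced theories refer to a marked component.

The first conjecture concerns HOMFLY-PT homology $H(L)$ and its reduced version $\overline H(L)$. It is due to Dunfield, Gukov and Rasmussen, and we use the formulation for links in \cite{Dow}.

\begin{conj}[\cite{DGR}]\label{conjDGR}
Every link $L$ admits spectral sequences $H(L)\Rightarrow\hfk(L)$ and $\overline H(L)\Rightarrow\widehat{\hfk}(L)$.
\end{conj}

Here $\hfk(L)$ is two copies of $\hfk^-(L)$, and $\widehat{\hfk}(L)$ is obtained from $\cfk^-(L)$ by setting the variable of the marked component to zero.

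The second conjecture concerns $\sln$ homology $H_n(L)$. In \cite{Dow}, Dowlin introduced Floer theories $\hfk_n(L)$ and $\widehat{\hfk}_n(L)$, graded by the combination $\gr_n=-nM+2(n-1)A$ of the Maslov and Alexander gradings. For a knot, $\hfk_n(K)$ comes from the master complex $\cfk_{U,V}(K)$ by imposing $UV=0$ and $V=nU^{n-1}$, and $\widehat{\hfk}_n(K)=\widehat{\hfk}(K)$ when $n\ge2$. Write $\bgr_n$ for the quantum grading on $H_n(L)$ and $\bgr_v$ for twice the homological grading.

\begin{conj}[{\cite[Conjecture 1.6]{Dow}}]\label{conjDow}
For all $L$ and $n\ge1$ there are spectral sequences $H_n(L)\Rightarrow\hfk_n(L)$ and $\overline H_n(L)\Rightarrow\widehat{\hfk}_n(L)$, in which $\bgr_n+\frac n2\bgr_v$ induces $\gr_n$.
\end{conj}

The case $n=1$ is easy, and \cite{Dow} verifies the conjecture for several families of knots. For $n=2$, Dowlin \cite{DowKh} later constructed the reduced spectral sequence for knots, with a relative grading, and a version for pointed links. Nahm \cite{Nahm} constructed reduced, unreduced and equivariant analogues for $n=2$ over $\mathbb F_2$. For $n\ge3$, the Euler characteristics were compared by Gu and Manion \cite{GM}. The ungraded inequality $\dim\overline H_n(K)\ge\dim\widehat{\hfk}(K)$ follows from \cite{DowKh} and Wedrich's rank-reducing spectral sequences \cite{Wed}. The conjecture itself is listed as open for $n\ge3$ in recent work of Wells \cite{Wells}. We prove it in full.

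\begin{thm}\label{thmA}
For every link $L$ and every $n\ge1$ there are spectral sequences
\[ E_2=H_n(L)\ \Rightarrow\ \hfk_n(L),\qquad E_2=\overline H_n(L)\ \Rightarrow\ \widehat{\hfk}_n(L), \]
in which $\bgr_n+\frac n2\bgr_v$ induces $\gr_n$. The differential $d_r$ has $(\bgr_n,\bgr_v)$-degree $(-n(r-1),2r)$, and it vanishes when $r$ is even.
\end{thm}

Thus each $d_r$ raises $\gr_n$ by $n$, as the differential of $\cfk_n(L)$ does. (The statement in \cite{Dow} prints the opposite sign.) Both spectral sequences are specializations of a single one. Put $W(U)=U^n+s_{n-1}U^{n-1}+\dots+s_1U$, where the $s_j$ are variables.

\begin{thm}\label{thmB}
Let $\cH$ be a Heegaard diagram for $L$ with one pair of basepoints on each component. There is a spectral sequence whose $E_2$ page is the $U(n)$-equivariant $\sln$ homology of $L$ and which converges to the homology of
\[ \cfk_{U,V}(\cH)[s_1,\dots,s_{n-1}]\,\big/\,\big(V_i-W'(U_i)\big). \]
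For a knot $K$ and $n\ge2$, this homology is $H_*(\cfk_{U,V}(K))\otimes\Q[s_2,\dots,s_{n-1}]$.
\end{thm}

The strongest earlier result on Conjecture \ref{conjDGR} is that of Beliakova, Putyra, Robert and Wagner \cite{BPRW}. For a knot, they connect $\overline H(K)$ to $\widehat{\hfk}(K)$ by two successive spectral sequences through $\mathfrak{gl}_0$ homology. Manolescu \cite{Man} had conjectured that one spectral sequence suffices, namely that of an untwisted cube of resolutions. By taking $n$ large we obtain such a spectral sequence for all links.

\begin{thm}\label{thmC}
For every link $L$ there are spectral sequences
\[ E_2=H(L)\ \Rightarrow\ \hfk(L),\qquad E_2=\overline H(L)\ \Rightarrow\ \widehat{\hfk}(L). \]
The differential $d_r$ has degree $(0,2-2r,2r)$ for the triple grading $(\bgr_q,\bgr_h,\bgr_v)$, and the gradings on the limit are $A=-\frac12\bgr_q$ and $M=-\bgr_q-\frac12(\bgr_h+\bgr_v)$.
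\end{thm}

For $n\ge3$ the grading in Theorem \ref{thmA} has a topological consequence.

\begin{cor}\label{corgenus}
Let $K$ be a knot of Seifert genus $g(K)$, and let $n\ge3$. The largest and smallest values of $\bgr_n+\frac n2\bgr_v$ on $\overline H_n(K)$ differ by at least $2(n-2)g(K)$.
\end{cor}

We follow the strategy proposed in \cite{Dow}, which is to compare two oriented cubes of resolutions. There are two obstacles. The first is that the $\mathbf z$ basepoints carry different weights at a crossing and at its smoothing, so the skein triangle of Ozsv\'ath and Szab\'o \cite{OScube,Man} does not apply. In Section \ref{seccube} we treat the weights at a crossing as a module over a polynomial ring. After resolving that module, we can deform their skein map by an explicit formula.

The second obstacle is to identify the edge maps. Dowlin \cite{DowSing} computed the homology of his singular complexes with a basepoint filtration and Wagner's composition product \cite{Wag}, and Section \ref{secsing} adapts his method to our complexes. The method gives graded dimensions, but no natural isomorphism. In Section \ref{secss} we show that the Floer and $\sln$ homologies of a resolution are the same quotient of its top Hochschild homology. For this we let discs cross the puncture and pass to a potential with distinct critical points, in the manner of Gornik \cite{Gor}. The idea of reaching HOMFLY-PT homology through large $n$ also comes from \cite{DowSing}.

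\begin{rem}
We do not prove that the pages after $E_2$ are link invariants. Our singular complexes are defined as mapping cones, and we do not identify them at the chain level with the complexes $C_{F(n)}$ of \cite{Dow}.
\end{rem}

\section{A Cube of Resolutions for $\cfk_n(L)$}\label{seccube}

\subsection{Knot Floer Complexes with a Potential}\label{secpot}
We use the conventions of \cite{Dow}. In particular, moduli spaces are oriented so that $\alpha$-degenerations count $+1$ and $\beta$-degenerations count $-1$ \cite{AE}. Fix $\nu\ge2$, at least as large as any $n$ under consideration, and put
\[ \K=\Q[t,s_1,\dots,s_\nu],\qquad W(U)=\sum_{j=1}^{\nu}s_jU^j,\qquad P(U)=UW'(U)-t. \]
We write $W[x,y]=(W(x)-W(y))/(x-y)$, and similarly for other polynomials.

Let $\cH$ be a punctured Heegaard diagram for $L$, with puncture $p$. Let $w_{a(i)}$ and $w_{b(i)}$ be the basepoints joined to $z_i$ on the $\alpha$ and $\beta$ sides. Define $\cfk_W(\cH)$ to be the Floer complex over $\K[U_i]$ in which a disc is weighted by $U_i$ each time it covers $w_i$, by $V_i=W[U_{a(i)},U_{b(i)}]$ each time it covers $z_i$, and by $t$ each time it covers $p$. We use the bigrading
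\[ (h,q)=(M-2A,\,-2A). \]
The differential has degree $(-1,0)$, while $U_i$, $V_i$, $s_j$, $t$ have degrees $(0,2)$, $(-2,-2)$, $(-2,-2j)$, $(-2,0)$. \emph{Parity} always means $h$ modulo $2$. We need three specializations.
\begin{itemize}
\item Setting $W=0$ and $t=0$ gives $\cfk(L)$, with homology $\hfk(L)$.
\item Setting $W=U^n$ and $t=0$ gives $\cfk_n(L)$, graded by $\gr_n=q-nh$.
\item Setting $s_n=1$ and $s_j=0$ for $j>n$ gives a complex over $\K_n=\Q[t,s_1,\dots,s_{n-1}]$. It is graded by $\gr_n$, and the variables have positive degree.
\end{itemize}

The homotopy type of $\cfk_W(\cH)$, over $\K$ and one variable $U_i$ per component, depends only on $L$. The proof of \cite[Theorem 2.7]{Dow} applies unchanged. It specializes statements about the master complex of $L\sqcup\text{unknot}$, and we give the two basepoints of the unknot the weights $t$ and $1$.

Suppose that $\cH$ is obtained by adding a puncture next to $w_1$ in an unpunctured diagram $\cH'$ with one pair of basepoints on each component. The stabilization formula (\cite[Proposition 6.5]{OSlink}, \cite{AE}; compare \cite[Lemma 2.16]{Dow}) gives
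\begin{equation}\label{eqpuncture}
\cfk_W(\cH)\ \simeq\ \Cone\big(U_1V_1-t\colon \cfk_W(\cH')[t]\to\cfk_W(\cH')[t]\big)\ \simeq\ \cfk_W(\cH').
\end{equation}
Here $\cfk_W(\cH')$ is defined without $t$. So keeping $t$ as a variable undoes the puncture. In particular, setting $W=U^n$ and $U_1=0$ while keeping $t$ gives $\widehat{\cfk}_n(L)$.

We fix the absolute gradings by two conditions:
\begin{itemize}
\item[(N1)] $\hfk_1(L)\cong\Q$ lies in Maslov grading $0$.
\item[(N2)] After all $U_i$ are inverted, the smallest value of $h$ on $\hfk(L)$ is $0$.
\end{itemize}
Unpunctured complexes are graded so that \eqref{eqpuncture} lowers $(h,q)$ by $(1,1)$. For knots these are the conventions of \cite{Dow}. For links, other conventions differ from them by an overall shift.

\subsection{The Heegaard Diagram}
Let $D$ be a connected diagram of $L$ as the clockwise closure of a braid on $m\ge2$ strands. In local pictures the strands run south, so the braid axis lies to the west. Each edge $e$ carries a variable $U_e$ at its start and a variable $U'_e$ at its end. Let $R$ be the polynomial ring over $\Q$ in these variables, and let $N$ be their number. At a crossing we call the incoming variables $a$ (west) and $b$ (east), and the outgoing ones $c$ (west) and $d$ (east).

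\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.9]
\draw[red,thick,dashed] (0,1) ellipse (3.6 and 2.2);
\draw[blue,thick] (0,-1) ellipse (3.6 and 2.2);
\begin{scope}[rotate=120]
\draw[red,thick,dashed] (1.2,0) ellipse (1.7 and .65);
\draw[blue,thick] (-1.2,0) ellipse (1.7 and .65);
\draw[blue,thick] (3.5,0) ellipse (1.2 and .4);
\draw[red,thick,dashed] (-3.5,0) ellipse (1.2 and .4);
\end{scope}
\begin{scope}[rotate=60]
\draw[blue,thick] (3.7,0) ellipse (1 and .4);
\draw[red,thick,dashed] (-3.7,0) ellipse (1 and .4);
\end{scope}
\node at (-1.31,2.27) {$a$};  \node at (1.53,2.66) {$b$};
\node at (-1.53,-2.66) {$c$}; \node at (1.31,-2.27) {$d$};
\node at (0,0) {$\sC$};
\node at (-.45,.8) {$\sN$};   \node at (.45,-.8) {$\sS$};
\node at (-2,0) {$\sW$};      \node at (2,0) {$\sE$};
\fill (-.4,-.23) circle (2pt); \node at (-.85,-.45) {$y_{\sW}$};
\fill (.4,.23) circle (2pt);   \node at (.8,.45) {$y_{\sE}$};
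\node at (4.1,1.3) {$\sA_v$};  \node at (4.1,-1.3) {$\sB_v$};
\node at (.15,1.8) {$\sA'_v$}; \node at (-.15,-1.8) {$\sB'_v$};
\end{tikzpicture}
\caption{The diagram near a crossing $v$. The $\alpha$ curves are dashed. The four small discs belong to the adjacent edges.}\label{figcross}
\end{figure}

We use a variant of the planar diagram of \cite{OScube}. All of its curves bound discs in the plane.
\begin{itemize}
\item Along each edge $e$ we place an $\alpha$-disc $\sA_e$ followed by a $\beta$-disc $\sB_e$. They overlap in a bigon containing a basepoint $z_e$.
\item At each crossing $v$ we place $\alpha$-discs $\sA'_v\subset\sA_v$ and $\beta$-discs $\sB'_v\subset\sB_v$ as in Figure \ref{figcross}. The bigons marked $a,b,c,d$ contain the $\mathbf w$ basepoints with those variables.
\end{itemize}
The regions outside all the discs correspond to the faces of $D$, and we call them \emph{faces}. The puncture lies in the unbounded face. Each edge has three \emph{middle regions}: the bigon containing $z_e$, the part of $\sA_e$ in no other disc, and the part of $\sB_e$ in no other disc.

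Two $\mathbf z$ basepoints remain to be placed at each crossing. Placing them in $\sN$ and $\sS$ gives the oriented smoothing. Placing them in $\sC$ and $\sE$ gives a positive crossing, and placing them in $\sC$ and $\sW$ gives a negative crossing.

Along the oriented boundary of a domain from $x$ to $y$, the $\alpha$ arcs run from $x$ to $y$. For example, the bigon $\sC$ runs from $y_{\sW}$ to $y_{\sE}$. Assign commuting weights to all regions, and let $\wt(\phi)$ be the product of the weights covered by $\phi$, with multiplicity. To \emph{block} a region is to give it weight $0$. The operator $\partial x=\sum_{y}\sum_{\mu(\phi)=1}\#\widehat{\mathcal M}(\phi)\wt(\phi)\,y$ satisfies
\begin{equation}\label{eqcurv}
\partial^2=\sum_{X\in\pi_0(S^2\setminus\alpha)}\wt(X)-\sum_{X\in\pi_0(S^2\setminus\beta)}\wt(X).
\end{equation}
This is the count of ends in \cite[Lemma 2.4]{Dow}, which holds one homotopy class at a time.

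The sums are finite. Indeed, periodic domains are combinations of the components $X$, each of which has index $2$ and contains exactly one point of $\mathbf w\cup\{p\}$. A nonnegative periodic domain of index $0$ therefore misses $p$, so it is a combination of bounded components. Each bounded component contains a region lying in no other. Hence the coefficients are nonnegative, and since they sum to zero they vanish.

\subsection{Coefficient Systems}
At a positive crossing put $y_v=y_{\sE}$, and give $\sC,\sE,\sN,\sS$ the weights $\xi_1,\xi_2,\eta_1,\eta_2$. At a negative crossing put $y_v=y_{\sW}$, and give these weights to $\sN,\sS,\sC,\sW$. The $\mathbf w$ basepoints are weighted by their variables, $z_e$ by $V_e=W[U_e,U'_e]$, and $p$ by $t$. All other regions have weight $1$ unless we say otherwise. Then \eqref{eqcurv} becomes
\[ \partial^2=\sum_e\big(W(U_e)-W(U'_e)\big)+\sum_v\Omega_v,\qquad \Omega_v=a\xi_1\eta_1+b\xi_2\eta_2-c'\xi_1\eta_2-d'\xi_2\eta_1, \]
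where $(c',d')=(d,c)$ at a positive crossing and $(c',d')=(c,d)$ at a negative one. Giving $\xi_i$ degree $(0,0)$ and $\eta_i$ degree $(-2,-2)$ defines a relative bigrading on the generators.

Let $R_v=\K[a,b,c,d]$ and $T_v=R_v[\xi_1,\xi_2,\eta_1,\eta_2]$. Give $T_v$ a further grading, the \emph{charge}, which is $1$ on $\xi_i$ and $-1$ on $\eta_i$. For a generator $x$, let $\chi_v(x)$ be $1$ if $y_v\in x$ and $0$ otherwise. The four weighted regions are the quadrants at $y_v$. So for $\phi\in\pi_2(x,y)$, the charge of $\wt(\phi)$ at $v$ is $\chi_v(y)-\chi_v(x)$. Put $\Delta_vW=W(a)+W(b)-W(c)-W(d)$.

\begin{defn}
A \emph{coefficient system} $\cE$ at $v$ consists of free bigraded $R_v$-modules $\cE^0$ and $\cE^1$, an associative action of the elements of $T_v$ of charge $j-i$ as maps $\cE^i\to\cE^j$, and an operator $\delta$ of degree $(-1,0)$ on each $\cE^i$. The operator commutes with the action and satisfies $\delta^2=\Delta_vW-\Omega_v$. Given a system $\cE_v$ at each crossing, define
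\[ \cC(\{\cE_v\})=\bigoplus_x\ x\otimes\bigotimes_v\cE_v^{\chi_v(x)}, \]
with tensor products over $\K$ and differential $\partial+\sum_v\delta_v$, using the Koszul sign rule.
\end{defn}

The differential squares to $\sum_e(W(U_e)-W(U'_e))+\sum_v\Delta_vW=0$. The construction is exact in each $\cE_v$ and takes mapping cones to mapping cones. It also makes sense after specializing $\K$. Our systems will be the parts of charge $0$ and $1$ of graded $T_v$-modules, and $h$ will be bounded above on all of them.

The two basic systems have $\delta=0$ and one copy of $R_v$ in each charge, with the generator of charge $0$ in degree $(0,0)$. The actions are
\begin{align*}
\cE_\xi&:\quad \xi_1=\xi_2=1,\quad \eta_1=W[a,d'],\quad \eta_2=W[b,c'],\\
\cE_\eta&:\quad \eta_1=\eta_2=1,\quad \xi_1=W[a,c'],\quad \xi_2=W[b,d'].
\end{align*}
Each amounts to a placement of the $\mathbf z$ basepoints. At a positive crossing, $\cE_\xi$ gives the smoothing and $\cE_\eta$ gives the crossing. At a negative crossing their roles are exchanged.

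Suppose that $\cE=\mathcal P\otimes\bigwedge(e_1,\dots,e_k)$ and $\delta=\sum_i(f_i\iota_i+g_ie_i)$, where $\iota_i$ is the contraction dual to $e_i$. We call $\cE\to\cE'$ a \emph{Koszul resolution} if $\cE'$ has $\delta=0$ and the complex $(\cE,\sum f_i\iota_i)$ resolves $\cE'$ in charges $0$ and $1$.

\begin{lem}\label{lemres}
A Koszul resolution at one crossing induces a homotopy equivalence on $\cC$, whatever the systems at the other crossings.
\end{lem}

\begin{proof}
The induced map is a split surjection of modules. On the kernel of $\cE\to\cE'$, choose an $R_v$-linear contraction of $\sum f_i\iota_i$ that raises exterior degree by one. Its anticommutator with the total differential is the identity plus terms that raise exterior degree, so it is invertible. Hence the kernel of the induced map is contractible.
\end{proof}

\subsection{The Skein Map}
We have $\Delta_vW-\Omega_v=\sum_{i=1}^3f_ig_i$, where
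\begin{align*}
f&=\big(W[a,d']-\xi_1\eta_1,\ \ W[b,c']-\xi_1\eta_2,\ \ \xi_1-\xi_2\big),\\
g&=\big(a-d',\ \ b-c',\ \ b\eta_2-d'\eta_1\big).
\end{align*}
Let $\cK=T_v\otimes\bigwedge(e_1,e_2,e_3)$ with $\delta=\sum(f_i\iota_i+g_ie_i)$, where $e_3$ has charge $1$ and $e_1,e_2$ have charge $0$. In charge $j\ge0$, the module $T_v/(f_3)$ is $\xi_1^jR_v[\xi_1\eta_1,\xi_1\eta_2]$. On it $f_1,f_2$ is a regular sequence with quotient $R_v$. Thus $\cK\to\cE_\xi$ is a Koszul resolution.

\begin{lem}\label{lemskein}
There is a closed morphism $\varphi\colon\cK\to\cE_\eta$ of degree $(0,0)$ with the following property. At $W=0$ it is the composite of $\cK\to\cE_\xi$ with the map $\varphi_0\colon\cE_\xi\to\cE_\eta$ that is the identity in charge $0$ and zero in charge $1$.
\end{lem}

\begin{proof}
On $\cE_\eta$ the elements $f_i,g_i$ act by elements $\bar f_i,\bar g_i\in R_v$ with $\sum\bar f_i\bar g_i=0$. The sequence $\bar g=(a-d',b-c',b-d')$ is regular. Hence there is a skew-symmetric matrix $(\lambda_{ij})$ over $R_v$ with
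\[ \bar f_i+\sum_j\bar g_j\lambda_{ji}=0. \]
The $\bar f_i$ are homogeneous and linear in $s_1,\dots,s_\nu$, so we may choose the $\lambda_{ij}$ to be as well. Define a $T_v$-linear map by $\varphi(1)=1$ and $\varphi(e_ie_j)=\lambda_{ij}$, with $\varphi=0$ in odd exterior degree. The displayed equation says that $\varphi\delta(e_i)=0$. It also implies that
\[ \varphi\delta(e_1e_2e_3)=\bar f_1\lambda_{23}-\bar f_2\lambda_{13}+\bar f_3\lambda_{12}=0, \]
since the six terms obtained by substitution cancel in pairs. So $\varphi$ is closed. At $W=0$ the $\lambda_{ij}$ vanish and the $\xi_i$ act on $\cE_\eta$ by zero, which gives the last assertion.
\end{proof}

The map $\varphi_0$ is the skein map of \cite{OScube}. Let $[1]$ denote the shift that raises $h$ by one. We define the system $\cX$ of the singular resolution, and the edge map, as follows.
\begin{itemize}
\item At a positive crossing, the smoothing is represented by $\cK$. We put $\cX=\Cone(\varphi)[-1]$, and the edge map is the projection $\cX\to\cK$.
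\item At a negative crossing, the smoothing is represented by $\cE_\eta$. We put $\cX=\Cone(\varphi)$, and the edge map is the inclusion $\cE_\eta\to\cX$.
\end{itemize}
This assigns a complex $\cC(S)$ to each complete resolution $S$ of $D$. The edge maps commute because they act on different tensor factors. Let $\cC(D)$ be the total complex of the resulting cube. A subscript $0$, as in $\cC_0(S)$, will mean that $W=0$ and $t=0$.

\begin{prop}\label{propcube}
The complex $\cC(D)$ is homotopy equivalent to $\cfk_W(L)$. Each $\cC(S)$ is homotopy equivalent to a free complex of finite rank over $R\otimes\K$.
\end{prop}

\begin{proof}
Cancelling an identity map shows that the cone of the edge map is homotopy equivalent to $\cE_\eta$ at a positive crossing, and to a shift of $\cK$ at a negative one. The first claim now follows from Lemma \ref{lemres}. By the same lemma, $\cC(S)$ is an iterated cone of complexes equivalent to ones of finite rank.
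\end{proof}

\begin{lem}\label{lemsing}
Set $W=0$ and $t=0$, block any collection of faces and middle regions, and fix systems at the crossings other than $v$. Let $I$ be the complex spanned by the generators containing $y_v$, with the four quadrants at $y_v$ blocked. Then the complex with $\cX$ at $v$ is quasi-isomorphic over $R$ to
\[ I\xrightarrow{\ L_v\ }I,\qquad L_v=a+b-c-d. \]
If $v$ is positive, the generators of the target have the degrees that they have in the complex of the smoothing. If $v$ is negative, these degrees are shifted by $(-1,-2)$.
\end{lem}

\begin{proof}
By Lemmas \ref{lemres} and \ref{lemskein} we may replace $\varphi$ with $\varphi_0$. Let $T'=\Q[a,b,c,d,\xi,\eta]$, with $\xi_i$ acting as $\xi$ and $\eta_i$ as $\eta$, so that $\Omega_v=L_v\xi\eta$. For $i=0,1$, let $\cK_i=T'\oplus T'e$ be generated in charge $i$, with $\delta e=\xi\eta$ and $\delta1=-L_ve$. Then $\cK_0\to\cE_\xi$ and $\cK_1\to\cE_\eta$ are Koszul resolutions, and $\eta\colon\cK_0\to\cK_1$ lifts $\varphi_0$.

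This lift is injective. Its cokernel is zero in charge $0$, and in charge $1$ it is the two-term complex $1\mapsto-L_ve$ over $\Q[a,b,c,d]$. This gives the quasi-isomorphism. The element $1\in\cK_1$ has degree $(2,2)$, like the generator of $\cE_\eta^1$, so $e$ has degree $(1,0)$. The generator of $\cE^1_\xi$ has degree $(0,0)$. The stated degrees follow from the definition of $\cX$.
\end{proof}

\begin{lem}\label{lemhtpy}
The elements $U_e-U'_e$ and $P(U_e)$ are null-homotopic on each $\cC(S)$, by homotopies that commute with the edge maps. If the system at $v$ is that of the crossing, then $a-d$ is null-homotopic. The latter also holds in the blocked complexes of Lemma \ref{lemsing}.
\end{lem}

\begin{proof}
Differentiate \eqref{eqcurv} with respect to the weight of one region, and then specialize the weights. The derivative of $\partial$ is a null-homotopy of the derivative of the right side. The bigon containing $z_e$ gives $U_e-U'_e$. The middle region in $\sA_e\setminus\sB_e$ lies in the same component of $S^2\setminus\beta$ as $p$, so it gives $U_eV_e-t$. This is congruent to $P(U_e)$ modulo $U_e-U'_e$. Both homotopies act through the rings $T_v$, so they commute with morphisms of coefficient systems. At a crossing, the region $\sC$ gives $a-d$.
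\end{proof}

\section{Khovanov--Rozansky Homology}

\subsection{Algebraic Preliminaries}
We use two standard facts.
\begin{itemize}
\item[(A1)] Let $0\to C_0\to\dots\to C_m\to0$ be a complex of finitely generated graded free modules over a polynomial ring in $m$ variables. If its homology is finite-dimensional, it is exact except at $C_m$. This is the acyclicity lemma \cite{PS}.
\item[(A2)] Let $C$ be a complex of free graded $\K_n$-modules, bounded below in degree, whose differential is homogeneous and reverses a parity. If $H(C\otimes_{\K_n}\Q)$ lies in one parity, then the minimal model of $C$ has zero differential. So $H(C)$ is free, and its formation commutes with base change.
\end{itemize}

\begin{lem}\label{lemtrunc}
Let $C=\bigoplus_iC_i$ be a graded module with $C_i=0$ for large $i$. Let $\partial=\partial^{(-1)}+\partial^{(0)}+\partial^{(1)}+\cdots$ be a differential, where $\partial^{(j)}$ has degree $j$, and put $H_i=H_i(C,\partial^{(-1)})$.
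\begin{itemize}
\item[(a)] If $H_i=0$ for $i>m$, there are natural chain maps $(H_m,\partial^{(0)})\leftarrow C'\to(C,\partial)$, of which the first is a quasi-isomorphism. If also $H_i=0$ for $i<m$, so is the second.
\item[(b)] Over a field, $\dim H(C,\partial)\le\dim H_*$. If these dimensions are finite and equal, then a $\partial$-cycle whose lowest component is nonzero in $H_*$ is not a boundary.
\end{itemize}
\end{lem}

\begin{proof}
If $H_*=0$ then $(C,\partial)$ is acyclic, since we can raise the lowest degree of any cycle by subtracting a boundary. For (a), let $C'$ be the sum of $C_{>m}$ and the $\partial^{(-1)}$-cycles in $C_m$. Apply the preceding observation to the kernel of $C'\to H_m$ and to $C/C'$.

For (b), the perturbation lemma transfers $\partial$ to $H_*$. The transferred projection $C\to H_*$ differs from the original one by terms that raise degree. If the dimensions are equal, the transferred differential is zero, and the claim follows.
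\end{proof}

When $\partial^{(0)}=0$, part (a) gives a natural map $\pi\colon H_m\to H(C,\partial)$. It completes a class to a $\partial$-cycle by adding terms of higher degree.

\begin{lem}\label{lemcliff}
Let $(\cO,\mathfrak m)$ be the local ring of a point of $\C^N$. Let $C$ be a $\Z/2$-graded free complex of finite rank over $\cO$ that is not acyclic. If every element of $\mathfrak m$ is null-homotopic on $C$, then $\dim H(C/\mathfrak mC)\ge2^N$.
\end{lem}

\begin{proof}
We may assume that $C$ is minimal and nonzero. In local coordinates $u_i$, write $\partial\equiv\sum u_i\partial_i$ modulo $\mathfrak m^2$. The $\partial_i$ define an action of an exterior algebra on $C/\mathfrak mC$. A null-homotopy $H_j$ of $u_j$ satisfies $\partial_iH_j+H_j\partial_i=\delta_{ij}$ on this space. Taking successive graded commutators with the $H_j$ shows that $\partial_1\cdots\partial_N\ne0$. A vector not killed by this product generates a subspace of dimension $2^N$.
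\end{proof}

\subsection{Singular Braids}
Let $S$ be a closed singular braid on $m$ strands with no crossings and with $\sigma(S)$ singular vertices. We allow two-valent vertices, and a smoothed crossing consists of two of them. Each edge carries variables $U_e,U'_e$ as before. Let $U_1,\dots,U_m$ be the variables $U_e$ of the edges that meet a fixed ray from the axis, and put $R_0=\Q[U_1,\dots,U_m]$.

Let $B(S)$ be the quotient of the ring of edge variables by $a+b-c-d$ and $ab-cd$ at each singular vertex, and by the difference of the two variables at each two-valent vertex. Put
\[ K(S)=B(S)\otimes{\textstyle\bigwedge}(\theta_e),\qquad d_+=\sum_e(U_e-U'_e)\iota_e,\qquad d_-=\sum_e\widetilde Q[U_e,U'_e]\,\theta_e. \]
Here $\theta_e$ has degree $(h,q)=(1,2)$, and $\widetilde Q$ is an antiderivative of a chosen polynomial $Q$. Define
\[ \HH(S)=H(K(S),d_+),\qquad H_Q(S)=H(K(S),d_++d_-), \]
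extending scalars to the coefficients of $Q$. When $Q$ is a nonzero multiple of $U^n$ we write $H_n(S)$. This is the Soergel bimodule form of the Khovanov--Rozansky construction \cite{Kho,Ras}. It is obtained from the original by replacing the Koszul factorization at each vertex with the module that it resolves, as in Lemma \ref{lemtrunc}(a).

A \emph{coloring} $\gamma$ of $S$ labels the edges so that the edges of each color form disjoint embedded circles. In particular, two different colors meet at each singular vertex. For colors in $\{1,\dots,n\}$, let $\tau_v(\gamma)$ be $1$ if the larger color at $v$ enters and leaves on the east, $-1$ if it does so on the west, and $0$ otherwise. If $\gamma_i$ is the color of the edge carrying $U_i$, the $\sln$ polynomial of $S$ is the state sum \cite{MOY}
\[ \langle S\rangle_n=\sum_\gamma\sq^{\,\sum_v\tau_v(\gamma)+\sum_i(2\gamma_i-n-1)}. \]
We quote two results.
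\begin{itemize}
\item[(K1)] $\HH(S)$ is the Hochschild homology of a Soergel bimodule. It lies in degrees $0\le h\le m$ and is free of finite rank over $R_0$ (\cite{Kho,Ras}; see also \cite[Corollary 3.6]{GHMN}).
\item[(K2)] For the grading $q-(n+1)h$, the graded dimension of $H_n(S)$ is $\sq^{\sigma(S)}\langle S\rangle_n$ \cite{KR}. This includes $n=0$, where both vanish unless $S$ is empty.
\end{itemize}

A \emph{multicycle} $Z$ is a set of edges forming disjoint embedded circles in $S$. Let $k(Z)$ be the number of circles and $\sigma(Z)$ the number of singular vertices on them. Let $\tau(Z)$ be the number of these vertices at which $Z$ stays on the east, minus the number at which it stays on the west. Deleting $Z$ leaves a singular braid $S-Z$ on $m-k(Z)$ strands. Sorting the colorings by their edges of color $n$ gives a case of the composition product \cite{Wag}:
\begin{equation}\label{eqcomp}
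\langle S\rangle_n=\sum_Z\sq^{\,\tau(Z)+nk(Z)-m}\,\langle S-Z\rangle_{n-1}.
\end{equation}

A coloring $\gamma$ by complex numbers assigns a value to every variable. Write $\cO_\gamma$ for the local ring at this point and $\C_\gamma$ for its residue field.

\begin{lem}\label{lemKR}
\begin{itemize}
\item[(a)] If $Q$ is a nonzero multiple of $U^n$, then $(\HH(S),d_-)$ is a free resolution of $H_n(S)$ over $R_0$, with augmentation $\pi\colon\HH_m(S)\to H_n(S)$.
\item[(b)] Over $\K_n$, the module $H_P(S)$ is free, has parity $m$, and commutes with base change. The map $\pi_{KR}\colon\HH_m(S)\otimes\K_n\to H_P(S)$ of Lemma \ref{lemtrunc} is onto.
\item[(c)] For a coloring $\gamma$ by complex numbers, $\HH(S)\otimes\cO_\gamma\cong\cO'\otimes\bigwedge^*\C^m$, where $\cO'$ is a regular quotient of $\cO_\gamma$ of dimension $m$.
\item[(d)] If $Q\in\C[U]$ is nonzero and has distinct roots, then $H_Q(S)\cong\bigoplus_\gamma\C_\gamma$, summed over the colorings by roots of $Q$. It has parity $m$.
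\end{itemize}
\end{lem}

\begin{proof}
The operators $\theta_e$ and $\iota_e$ show that $U_e-U'_e$ acts by zero on $\HH(S)$, and that $Q(U_e)$ is null-homotopic on $(\HH(S),d_-)$. By (K1) and (A1), the homology of this complex lies in $h=m$ in case (a). The spectral sequence from it to $H_n(S)$ therefore collapses, which proves (a). Part (b) follows from (A2) and Nakayama's lemma.

At a singular vertex, $(a-c)(a-d)=0$ in $B(S)$, and exactly one factor is a unit at $\gamma$. So after localization, $K(S)$ is the complex of the $m$ monochromatic circles of $\gamma$. This gives (c). In case (d), it shows that each coloring contributes one summand $\C_\gamma$. For constant $Q$ there is nothing more to prove. Otherwise $Q$ is, up to a scalar, a specialization of $P$ with $n=\deg Q$. By (b) and (K2), $H_Q(S)$ has parity $m$ and its dimension is the number of colorings, so there are no other summands.
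\end{proof}

\subsection{Links}
For a resolution $S$ of $D$, let $\sigma_\pm$ count the singular vertices that come from positive and negative crossings, and put $j=\sigma_--\sigma_+$. In the cube of resolutions, shift $q$ on $K(S)$ by $-2\sigma_-$. The edge map at a positive crossing is the projection from the singular resolution to the smoothing. At a negative crossing it is multiplication by $a-d$, from the smoothing to the singular resolution.

The homologies of the cubes of $\HH(S)$, $H_n(S)$ and $H_P(S)$ are $H(L)$, $H_n(L)$ and the equivariant homology of Krasner \cite{Kra}. For the last of these, note that $P/n$ is the universal monic polynomial of degree $n$ over $\K_n$. We follow the chirality convention of \cite{Ras,Dow}. If $\writhe$ is the writhe of $D$, the invariant gradings on $H_n(L)$ are
\begin{equation}\label{eqgrn}
\bgr_n=q-(n+1)h+(n-1)\writhe,\qquad \bgr_v=2j,
\end{equation}
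and those on $H(L)$ are
\begin{equation}\label{eqgrH}
\bgr_q=q-2h+m-\writhe,\qquad \bgr_h=m+\writhe-2h,\qquad \bgr_v=2j+\writhe-m.
\end{equation}
Let $U_1$ lie on the marked component. The cube of $H_n(S)/U_1$ computes $\overline H_n(L)$, after $\bgr_n$ is raised by $n-1$. The cube of $\HH(S)/U_1$ computes $\overline H(L)\otimes(\Q\{1,-1,-1\}\oplus\Q\{1,1,-1\})$.

\section{The Complex of a Singular Link}\label{secsing}

\subsection{The Face Filtration}
Fix a complete resolution $S$ of $D$, and set $t=0$ until Section \ref{seccons}. The curves $\partial\sA_e$ and $\partial\sB_e$ meet in a west point and an east point. For a generator $x$, let $Z(x)$ be the set of edges at which $x$ contains neither point. At each crossing, $Z(x)$ has as many incoming as outgoing edges, so it is a cycle in $D$. For $e\notin Z(x)$, put $\epsilon_e(x)=0$ if $x$ contains the west point and $\epsilon_e(x)=1$ if it contains the east point.

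Let $\phi\in\pi_2(x,y)$. Let $n_e$ be its multiplicity at $z_e$, let $r_e,r'_e$ be its multiplicities in the other two middle regions, and let $n_f,n_{f'}$ be those in the faces west and east of $e$. The corner conditions at the two points are
\begin{equation}\label{eqcorner}
\begin{aligned}
n_e+n_f-r_e-r'_e&=[\text{west}\in x]-[\text{west}\in y],\\
n_e+n_{f'}-r_e-r'_e&=[\text{east}\in y]-[\text{east}\in x],
\end{aligned}
\end{equation}
where a bracket is $1$ if its condition holds and $0$ otherwise. Suppose that $\phi$ misses $p$. Subtracting the two equations shows that its multiplicity in any face is the clockwise winding number of $Z(y)-Z(x)$ about that face.

The sum of the winding numbers of $Z(x)$ about all faces therefore defines a finite filtration of $\cC(S)$. The associated graded complex is obtained by blocking the faces, and it splits as $\bigoplus_Z\cC(S,Z)$. The summand $\cC(S,\emptyset)$ is a quotient complex of $\cC(S)$. The edge maps respect this structure.

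Now set $W=0$, and block all middle regions as well as all faces. By \eqref{eqcorner}, the resulting complex splits according to $Z$ and the $\epsilon_e$. Let $\cG(S,Z)$ be the summand with cycle $Z$ and all $\epsilon_e=0$.

\begin{lem}\label{lemG}
The complex $\cG(S,Z)$ is acyclic unless $Z$ is a multicycle of $S$. In that case its homology is the cyclic $R$-module $B(S-Z)$, on which the variables of $Z$ act by zero. The generator $g_Z$ of this module satisfies
\[ \deg g_Z-\deg g_\emptyset=\big(-k(Z),\ \sigma(Z)+\tau(Z)\big). \]
\end{lem}

\begin{proof}
\emph{Simplifying the diagram.} At each singular vertex, apply Lemma \ref{lemsing}. A domain that fixes $y_v$ and misses its four quadrants has no boundary on $\partial\sA'_v$ or $\partial\sB'_v$. So we may delete these two curves, block the bigon $\sA_v\cap\sB_v$, and tensor with the Koszul complex of $L_v$.

At a smoothed crossing, Lemma \ref{lemres} lets us use the basic system. Then $\sN,\sS$ are blocked and $\sC,\sE,\sW$ have weight $1$. Remove the bigon $\sC$ by an isotopy. Then slide $\partial\sA_v$ over $\partial\sA'_v$, and $\partial\sB_v$ over $\partial\sB'_v$, to separate the two strands. These moves cross no basepoints, including those that mark blocked regions. They therefore induce homotopy equivalences over $R$ that preserve the relative bigrading. The relations \eqref{eqcorner} hold for the triangles that are counted, so $Z$ and the $\epsilon_e$ are preserved too.

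In the new diagram, each vertex of $S$ has one $\alpha$-disc $\sA$ and one $\beta$-disc $\sB$, which overlap in a blocked bigon. Generators with cycle $Z$ exist only when $Z$ is a multicycle.

\emph{The differential.} At a vertex off $Z$, a generator contains one corner of $\sA\cap\sB$. The only nonzero local domains are the bigons $\sA\setminus\sB$ and $\sB\setminus\sA$. At a vertex on $Z$, a generator contains one corner of each of the two $\mathbf w$-bigons on $Z$, and only these bigons can be covered. Thus every domain is a disjoint union of bigons, each running from east to west. The complex is a Koszul complex on the following elements:
\begin{itemize}
\item $L_v$ at every singular vertex;
\item $ab\pm cd$ at a singular vertex off $Z$;
\item $a\pm c$ or $b\pm d$ at a two-valent vertex off $Z$;
\item the variables of $Z$.
\end{itemize}
This sequence is regular. So the homology is a cyclic module, which is a tensor product over the vertices. It is generated by the generator $g_Z$ whose points all lie on the west side.

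To find the signs, return to the original complex with general $W$. Block the faces and the middle regions of the edges off $Z$. The square of the differential is then $-\sum_{e\notin Z}(W(U_e)-W(U'_e))$. The terms linear in $s_1$ and $s_2$ show that this sum annihilates $H(\cG(S,Z))$ for $W=U$ and for $W=U^2$. The contributions of different vertices have positive degree and lie in different tensor factors, so each vanishes. The case $W=U$ forces minus signs at the two-valent vertices, and $W=U^2$ forces them at the singular ones. Hence the module is $B(S-Z)$.

\emph{The degrees.} In the new diagram, a class $\phi\in\pi_2(x,y)$ that misses $p$ satisfies
\[ h(x)-h(y)=\mu(\phi)-2n^{(1)}-2n^{(2)},\qquad q(x)-q(y)=2n_{\mathbf w}-2n^{(1)}-4n^{(2)}. \]
Here $n^{(2)}$ counts the blocked bigons at singular vertices, and $n^{(1)}$ counts those at two-valent vertices and on edges. Indeed, both right sides vanish on periodic domains that miss $p$, and they are correct on classes that miss these bigons.

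Let $Z'$ be obtained from $Z$ by adding a circle $\Gamma$. Let $\phi$ be the polygon enclosed by the chain of discs along $\Gamma$. Its corners are convex and lie on the west side, and it runs from $g_Z$ to $g_{Z'}$. Regard each $z_e$ as a two-valent vertex of $S$, so that the $\mathbf w$ basepoints correspond to the arcs between vertices. Suppose that $\ell$ vertices lie strictly inside $\Gamma$. Then $\phi$ has $\ell$ points of $g_Z$ in its interior, so $\mu(\phi)=1+2\ell$, and $n^{(1)}+n^{(2)}=\ell$. Hence $h(g_{Z'})=h(g_Z)-1$.

Next, $n^{(1)}+2n^{(2)}$ counts the arcs that end strictly inside $\Gamma$, and $n_{\mathbf w}$ counts those that also start there. So $q(g_{Z'})-q(g_Z)$ is twice the number of arcs from $\Gamma$ to the inside. Equally many arcs run in the other direction, so it equals the number of arcs attached to $\Gamma$ from the inside. A singular vertex contributes $2$, $1$ or $0$ of these, according as $\Gamma$ stays east, changes sides, or stays west. The total is $\sigma(\Gamma)+\tau(\Gamma)$.
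\end{proof}

\begin{prop}\label{propZ}
Specialize $W$ to any polynomial with rational or complex coefficients, possibly zero. If $Z$ is not a multicycle of $S$, then $\cC(S,Z)$ is acyclic. Otherwise it is quasi-isomorphic over $R$ to $(K(S-Z),d_++d_-)$ with $Q=W'$, and $g_Z$ corresponds to $1$.
\end{prop}

\begin{proof}
Grade $\cC(S,Z)$ by $h'=h-\sum_{e\notin Z}\epsilon_e$, with the specialized coefficients in degree $0$. Consider a term of the differential. Put $\ell=\sum_{e\notin Z}(n_e+r_e+r'_e)$, and let $i$ be the order of the term in the $s_j$, not counting the factors $V_e$ with $e\notin Z$. The term changes $h$ by $-1+2i+2\sum_{e\notin Z}n_e$. By \eqref{eqcorner} it changes $\epsilon_e$ by $n_e-r_e-r'_e$. So it changes $h'$ by $2i+\ell-1$.

We apply Lemma \ref{lemtrunc} to this grading. The part $\partial^{(-1)}$ consists of the terms with $i=\ell=0$. For such a term and $e\in Z$ we have $n_e=0$, and then $r_e=r'_e=0$ by \eqref{eqcorner}. So $\partial^{(-1)}$ is the differential with $W=0$ and all middle regions blocked. The next part is
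\[ \partial^{(0)}=\sum_{e\notin Z}\big(V_e\Theta_e+\Phi_e+\Phi'_e\big), \]
where $\Theta_e$, $\Phi_e$ and $\Phi'_e$ count the discs with $\ell=1$ that cover the middle region in $\sA_e\cap\sB_e$, $\sA_e\setminus\sB_e$ and $\sB_e\setminus\sA_e$ respectively.

Give the middle regions independent weights, and read off the quadratic terms of \eqref{eqcurv}. On the homology of $\partial^{(-1)}$, the three families of operators square to zero and anticommute, except that
\[ \Phi_e\Theta_e+\Theta_e\Phi_e=U_e,\qquad \Phi'_e\Theta_e+\Theta_e\Phi'_e=-U'_e. \]
In a domain counted by $\Theta_e$, the bigon at $z_e$ is a connected component. It has index one, so it is the whole domain. Thus $\Theta_e$ replaces the west point with the east point, up to sign.

It follows that the homology of $\partial^{(-1)}$ is $H(\cG(S,Z))\otimes\bigwedge(\theta_e)_{e\notin Z}$, with $\Theta_e$ acting as $\theta_e$. The operators $\Phi_e,\Phi'_e$ lower $\epsilon_e$, so the relations force $\Phi_e=U_e\iota_e$ and $\Phi'_e=-U'_e\iota_e$. Hence $\partial^{(0)}$ induces $d_++d_-$. By Lemma \ref{lemG} this homology lies in a single degree $h'$, and Lemma \ref{lemtrunc}(a) finishes the proof.
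\end{proof}

\subsection{The Edge Maps}

\begin{lem}\label{lemedge}
The generators $g_\emptyset$ can be scaled so that the quasi-isomorphisms between $\cC_0(S,\emptyset)$ and $(K(S),d_+)$ carry the edge maps to those of Khovanov and Rozansky.
\end{lem}

\begin{proof}
Let $S_\times$ and $S_\circ$ differ only at $v$, where $S_\times$ is singular and $S_\circ$ is smoothed. The edge map commutes with the $\Theta_e$, so it suffices to compute it on the homology of $\cG(\,\cdot\,,\emptyset)$. The curves in the diagram do not depend on the sign of $v$, so we may consider both signs at once. We obtain homogeneous $R$-linear maps
\[ \psi_+\colon B(S_\times)\to B(S_\circ),\qquad \psi_-\colon B(S_\circ)\to B(S_\times). \]
The cone of either edge map is equivalent to the complex with a crossing at $v$. By Lemma \ref{lemhtpy} its homology is killed by $a-d$. Since $a-d\ne0$ in $B(S_\circ)$, both maps are nonzero.

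In the complex of the smoothing, the bigon $\sC$ has weight $1$. Replacing $y_{\sE}$ with $y_{\sW}$ therefore raises the degree of a generator by $(1,0)$. Together with Lemma \ref{lemsing}, this shows that relative to the smoothing, the generator of $B(S_\times)$ lies $(0,2)$ lower in the negative case than in the positive case. So the $q$-degrees of the polynomials $\psi_+(1)$ and $\psi_-(1)$ sum to $2$.

The element $\psi_-(1)$ is killed by $a-c$. At $v$, the ring $B(S_\times)$ has the factor $\Q[a,c,d]/((a-c)(a-d))$, so $\psi_-(1)$ is divisible by $a-d$. Hence $\psi_+(1)$ is a nonzero scalar, and $\psi_-(1)$ is a nonzero scalar times $a-d$.

Both cubes commute, and the composites around their square faces are nonzero. The scalars thus form a $\Q^\times$-valued cocycle on the cube, which can be removed by rescaling. The maps of Lemma \ref{lemtrunc}(a) are natural, so the claim follows.
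\end{proof}

\subsection{The Homology at a Vertex}\label{seccons}
Projection to the summand $Z=\emptyset$ gives an $R$-linear map
\[ \rho\colon H(\cC_0(S))\to\HH(S), \]
which commutes with the edge maps by Lemma \ref{lemedge}. For now, grade $\cC(S)$ so that $g_\emptyset$ has degree $(0,0)$. Let $F(S)$ be the homology of $\cC(S)\otimes_\K\K_n$, in which $t$ is again a variable.

\begin{prop}\label{propF}
\begin{itemize}
\item[(a)] $H(\cC_0(S))$ is finitely generated over $R_0$. The map $\rho$ is an isomorphism in degrees $h\ge m$, and in all degrees after $U_1\cdots U_m$ is inverted.
\item[(b)] $F(S)$ is free over $\K_n$, has parity $m$, and commutes with base change. Its graded rank for $\gr_n$ is $\sq^{\sigma(S)+m}\langle S\rangle_n$.
\item[(c)] For any homomorphism $\K_n\to\C$ under which $P$ has distinct roots, $F(S)\otimes\C\cong\bigoplus_\gamma\C_\gamma$, summed over the colorings by roots of $P$.
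\end{itemize}
\end{prop}

\begin{proof}
(a) Apply Proposition \ref{propZ} with $W=0$. A multicycle with $k\ge1$ circles contributes $\HH(S-Z)$, with $h$ lowered by $k$. This is finitely generated over $R_0$, is killed by $U_1\cdots U_m$, and lies in degrees $h\le m-2k\le m-2$. The claims follow from the long exact sequence of $\cC_0(S)\to\cC_0(S,\emptyset)$.

(b) Take $W=U^n$ and $t=0$. A multicycle contributes $H_{n-1}(S-Z)$, in parity $(m-k)-k\equiv m$. So the spectral sequence of the face filtration collapses. By (K2), Lemma \ref{lemG} and \eqref{eqcomp}, the homology has graded dimension
\[ \sum_Z\sq^{\,\sigma(Z)+\tau(Z)+nk(Z)}\ \sq^{\,\sigma(S)-\sigma(Z)}\langle S-Z\rangle_{n-1}=\sq^{\sigma(S)+m}\langle S\rangle_n. \]
Now apply (A2) to a model of finite rank over $R\otimes\K_n$.

(c) By Lemma \ref{lemhtpy}, the variables act on the free module $F(S)$ by commuting matrices annihilated by $P$. Over the connected set of parameters where $P$ has distinct roots, these matrices are simultaneously diagonalizable, with locally constant multiplicities. Permuting the roots preserves the set of colorings. So it suffices to check one point of this set.

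Choose a point with $t=0$, so that the roots of $P$ are $0$ and the roots of $W'$. By Proposition \ref{propZ} and Lemma \ref{lemKR}(d), a multicycle $Z$ contributes $\C_\gamma$ for each coloring $\gamma$ whose edges of color $0$ are exactly $Z$. All contributions have parity $m$, so they all survive.
\end{proof}

\section{The Spectral Sequences}\label{secss}

\subsection{The $\sln$ Case}
Use $\rho$ to identify $H_m(\cC_0(S))$ with $\HH_m(S)$. Grade $\cC(S)\otimes_\K\K_n$ by the degree $h$ of its generators, with $\K_n$ in degree $0$. The differential then has components of degrees $-1,1,3,\dots$, and the first is the differential of $\cC_0(S)$. By Proposition \ref{propF}(a) and Lemma \ref{lemtrunc}, we obtain a map
\[ \pi_F\colon\HH_m(S)\otimes\K_n\to F(S). \]
It is linear over $R\otimes\K_n$, preserves $\gr_n$, and commutes with the edge maps.

\begin{thm}\label{thmkey}
There is a unique isomorphism $H_P(S)\to F(S)$ that carries $\pi_{KR}$ to $\pi_F$. It is linear over $R\otimes\K_n$ and commutes with the edge maps.
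\end{thm}

\begin{proof}
It suffices to show that $\pi_{KR}$ and $\pi_F$ have the same kernel. Since $\pi_{KR}$ is onto, we then get a unique injection $H_P(S)\to F(S)$, and it has the stated compatibilities. Both modules are free. For the grading induced by $q-nh$ on $\HH_m(S)$, both have graded rank $\sq^{\sigma(S)+m}\langle S\rangle_n$, by (K2) and Proposition \ref{propF}(b). So the injection is an isomorphism.

Call a homomorphism $\K_n\to\C$ \emph{generic} if it gives $P$ distinct nonzero roots. An element of a free $\K_n$-module is zero if and only if all its generic specializations are zero. Fix a generic specialization. Both $H_P(S)$ and $F(S)$ become $\bigoplus_\gamma\C_\gamma$. The $\gamma$-components of $\pi_{KR}$ and $\pi_F$ are $R$-linear maps $\HH_m(S)\to\C_\gamma$, and by Lemma \ref{lemKR}(c) such maps form a one-dimensional complex vector space. The component of $\pi_{KR}$ is nonzero. It remains to show that the component of $\pi_F$ is nonzero.

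Let $C$ be the specialized complex $\cC(S)$ localized at $\gamma$, and let $C_0=\cC_0(S)\otimes_R\cO_\gamma$. No variable vanishes at $\gamma$. So Proposition \ref{propF}(a) and Lemma \ref{lemKR}(c) give $H(C_0)\cong\cO'\otimes\bigwedge^*\C^m$. On the other hand, $C$ is not acyclic, by Proposition \ref{propF}(c). The elements $U_e-U'_e$ and $P(U_e)$ generate the maximal ideal of $\cO_\gamma$, and they are null-homotopic on $C$. Apply, in turn, Lemma \ref{lemcliff} to a finite-rank model of $C$, Lemma \ref{lemtrunc}(b), and the K\"unneth spectral sequence. We get
\[ 2^N\le\dim H(C\otimes\C_\gamma)\le\dim H(C_0\otimes\C_\gamma)\le\dim\Tor^{\cO_\gamma}_*(H(C_0),\C_\gamma)=2^m\cdot2^{N-m}. \]
So equality holds throughout.

Choose $\omega\in\HH_m(S)$ that generates the localization at $\gamma$. Since the K\"unneth spectral sequence collapses, $\omega$ is nonzero in $H(C_0\otimes\C_\gamma)$. The class $\pi_F(\omega)$ is represented by a cycle whose lowest component represents $\omega$. By the equality case of Lemma \ref{lemtrunc}(b), this cycle is nonzero in $H(C\otimes\C_\gamma)$. It is therefore nonzero in $H(C)=\C_\gamma$.
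\end{proof}

\begin{lem}\label{lemabs}
In $\cC(D)$, graded by \textup{(N1)} and \textup{(N2)}, the element $g_\emptyset$ of a resolution $S$ has degree
\[ (h,q)=(-j-\writhe,\ -2\sigma_--\writhe-m). \]
\end{lem}

\begin{proof}
Let $g$ be this element for the resolution that smooths every crossing. By Lemma \ref{lemedge}, the element for $S$ has degree $\deg g+(-j,-2\sigma_-)$. So it is enough to find $\deg g$.

After the variables are inverted, $\cC_0(D)$ is quasi-isomorphic to the total complex of the cube of $(K(S),d_+)$. Take homology in the cube directions first. At each crossing, the two-term complex of modules has homology $\Q[a,b,c,d]/(a-d,b-c)$, lying in the singular resolution. This raises $h$ by $1$ at a positive crossing and lowers it by $1$ at a negative one. What remains is a Koszul complex whose lowest homology is a Laurent polynomial ring, with one variable for each component of $L$. So (N2) gives $h(g)+\writhe=0$.

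Now take $n=1$ and $t=0$. Then $\langle S\rangle_1=0$ unless every crossing is smoothed. By Proposition \ref{propF}(b), $\hfk_1(L)$ lies in degree $\gr_1=q(g)-h(g)+m$. This is $0$ by (N1).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Filter $\cC(D)\otimes_\K\K_n$ by $j$. By Theorem \ref{thmkey}, the $E_1$ page is the cube of the $H_P(S)$, so $E_2$ is the equivariant $\sln$ homology. Proposition \ref{propcube} and \eqref{eqpuncture} identify the limit. For a knot and $n\ge2$, the relation $V=W'(U)$ eliminates $s_1$. This proves Theorem \ref{thmB}.

The homology at each vertex commutes with base change. So setting $W=U^n$ and $t=0$ gives a spectral sequence from $E_2=H_n(L)$ to $\hfk_n(L)$.

For the reduced version, set $W=U^n$ and keep $t$. The homology at a vertex is free over $\Q[t]$, and $t=nU_1^n$ on it. Hence $U_1$ acts injectively, with cokernel $H_n(S)/U_1$. After setting $U_1=0$ in the complex, the $E_1$ page is therefore the cube of the $H_n(S)/U_1$. By \eqref{eqpuncture} the limit is $\widehat{\hfk}_n(L)$.

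Consider a class of degree $(m,q)$ in the cube of the $\HH(S)$. By Lemma \ref{lemabs}, its image under $\pi_F$ has
\[ \gr_n=(q-\writhe-m)-n(m-j-\writhe), \]
which equals $\bgr_n+\frac n2\bgr_v$ by \eqref{eqgrn}. In the reduced case both sides are raised by $n-1$. The differential $d_r$ raises $j$ by $r$ and $\gr_n$ by $n$, which gives its bidegree. It reverses parity, while the part of $E_1$ in cube degree $j$ has parity $m-j-\writhe$. So $d_r=0$ for even $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corgenus}]
By \cite{OSgenus}, $\widehat{\hfk}(K)$ is nonzero in some bidegree $(M,A)$ with $A=g(K)$. By symmetry it is also nonzero in bidegree $(M-2A,-A)$. The two values of $\gr_n$ differ by $2(n-2)g(K)$, and by Theorem \ref{thmA} both occur in $\overline H_n(K)$.
\end{proof}

\begin{ex}
For the right-handed trefoil, $\overline H_n$ has generators in $(\bgr_n,\bgr_v)$-degrees $(2n-2,0)$, $(4n,-6)$ and $(2n+2,-4)$. The values of $\bgr_n+\frac n2\bgr_v$ are $2n-2$, $n$ and $2$. These agree with the values of $\gr_n$ on $\widehat{\hfk}$, which lies in $(M,A)=(0,1)$, $(-1,0)$ and $(-2,-1)$. Corollary \ref{corgenus} is an equality here.
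\end{ex}

\subsection{The HOMFLY-PT Case}
We now extend the isomorphism $\rho^{-1}$ from the top degree to all degrees.

\begin{thm}\label{thmHH}
There are $R$-linear isomorphisms $\Psi\colon\HH_i(S)\to H_i(\cC_0(S))$ that raise $q$ by $2(m-i)$ and commute with the edge maps.
\end{thm}

\begin{proof}
By Proposition \ref{propF}(a), $\cC_0(S)$ has a minimal model $(\bar C,\bar\partial_0)$ of finite rank over $R_0$. This model and $\HH(S)$ do not depend on $n$. Choose $n$ large compared with $m$ and with the $q$-degrees of their generators, for all resolutions $S$.

Put $W=s_nU^n$ and $t=0$. The perturbation lemma transfers the differential of $\cC(S)$ to a differential
\[ \bar\partial_0+s_n\bar\partial_1+s_n^2\bar\partial_2+\cdots \]
on $\bar C[s_n]$, where $\bar\partial_i$ has degree $(2i-1,2ni)$. The series terminates because $h$ is bounded above. Since $n$ is large, no matrix entry of any $\bar\partial_i$ is a nonzero constant.

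Let $C_n$ be this complex at $s_n=1$. Its homology is $H_n(S)$ by Theorem \ref{thmkey}. We have
\[ \rank\bar C=\dim H(C_n\otimes_{R_0}\Q)\le\dim\Tor^{R_0}_*(H_n(S),\Q)\le\rank\HH(S)=\rank H(\bar C,\bar\partial_0). \]
The two inequalities come from the K\"unneth spectral sequence and Lemma \ref{lemKR}(a), and the last equality comes from Proposition \ref{propF}(a). It follows that $\bar\partial_0=0$. Thus $H(\cC_0(S))=\bar C$ is free over $R_0$. By Proposition \ref{propF}(a) again, it lies in degrees $0\le h\le m$.

Now $\bar\partial_1$ is a differential. It is induced by the term of the differential of $\cC(S)$ that is linear in $s_n$, so it commutes with $R$ and with the edge maps. By Lemma \ref{lemhtpy}, $ns_nU_i^n$ is null-homotopic on $\bar C[s_n]$. Taking the terms linear in $s_n$ shows that $U_i^n$ is null-homotopic on $(\bar C,\bar\partial_1)$. By (A1), this complex is exact except at $h=m$. Its spectral sequence to $H(C_n)$ collapses, so it is a free resolution of $H_n(S)$.

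We now have two minimal graded free resolutions of $H_n(S)$, namely $(\HH(S),d_-)$ and $(\bar C,\bar\partial_1)$. The identity of $H_n(S)$ lifts to a homogeneous isomorphism $\Psi$ between them. Since $d_-$ raises $q$ by $2n+2$ and $\bar\partial_1$ raises it by $2n$, the map $\Psi$ raises $q$ by $2(m-i)$ on $\HH_i(S)$.

Let $f$ be an edge map from $S$ to $S'$, or multiplication by a variable, in which case $S'=S$. By Theorem \ref{thmkey}, the chain maps $f\Psi$ and $\Psi f$ lift the same map $H_n(S)\to H_n(S')$. They are therefore related by a homogeneous $R_0$-linear homotopy $\HH_i(S)\to\bar C_{i-1}(S')$. This homotopy has $q$-degree at most $2m+2-2n$, so it vanishes by the choice of $n$. Hence $f\Psi=\Psi f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Filter $\cC_0(D)$ by $j$. The limit is $\hfk(L)$, and $E_2=H(L)$ by Theorem \ref{thmHH}. Consider a class of degree $(i,q)$ in the cube of the $\HH(S)$. By Lemma \ref{lemabs} and \eqref{eqgrH}, its image has
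\[ M-2A=i-j-\writhe=-\tfrac12(\bgr_h+\bgr_v),\qquad -2A=q+2(m-i)-\writhe-m=\bgr_q. \]
This gives the formulas for $M$ and $A$, and with them the degree of $d_r$.

For the reduced version, let $\widehat{\cC}$ be $\cC(D)$ with $W=0$ and $U_1=0$, keeping $t$. By \eqref{eqpuncture} its homology is $\widehat{\hfk}(L)$, with $(h,q)$ raised by $(1,1)$. Here $P=-t$. So by Lemma \ref{lemhtpy}, the cone of $t$ on $\widehat{\cC}$ is isomorphic to $\widehat{\cC}\oplus\widehat{\cC}[-1]$ as a filtered complex. At each vertex, this cone maps quasi-isomorphically onto $\cC_0(S)/U_1$. The latter has homology $\HH(S)/U_1$, by Theorem \ref{thmHH} and (K1). Therefore
\[ E_2(\widehat{\cC})\oplus E_2(\widehat{\cC})[-1]\ \cong\ \overline H(L)\{1,-1,-1\}\oplus\overline H(L)\{1,1,-1\} \]
as triply graded vector spaces. On each side, the second summand is the first with $\bgr_h$ raised by $2$. These spaces are bounded in $\bgr_h$ and finite-dimensional in each triple degree, so $E_2(\widehat{\cC})\cong\overline H(L)\{1,-1,-1\}$. This shift also raises $(h,q)$ by $(1,1)$, and removing it from both $E_2$ and the limit completes the proof.
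\end{proof}

\end{document}
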